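\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{TheoremX}{Theorem}
\renewcommand{\theTheoremX}{\Alph{TheoremX}}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hhyp}{h_{\mathrm{hyp}}}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\CD}{\mathcal D}
\newcommand{\CP}{\mathcal P}
\newcommand{\hpsi}{\hat\psi}

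\begin{document}

\title[Barcode entropy of generic Hamiltonian diffeomorphisms]{Barcode
Entropy of Generic Hamiltonian Diffeomorphisms: Horseshoes in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that barcode entropy equals topological entropy for a
$C^\infty$-generic Hamiltonian diffeomorphism of a closed monotone symplectic
manifold of any dimension. This was conjectured by \c Cineli, Ginzburg and
G\"urel, who established the equality for surfaces. The result follows from a
generic version of Katok's approximation theorem in which no hyperbolicity is
assumed: on every closed symplectic manifold, the topological entropy of a
$C^\infty$-generic Hamiltonian diffeomorphism is the supremum of the entropies
of its horseshoes. We also construct a Hamiltonian diffeomorphism of a
four-torus with zero barcode entropy and positive topological entropy. Hence
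genericity cannot be dropped in any dimension above two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the relation between Floer theory and topological entropy
for Hamiltonian diffeomorphisms in dimensions greater than two. The link between
the two is the barcode entropy $\hbar$ of \c Cineli, Ginzburg and G\"urel,
\cite{CGG}: the exponential rate at which bars of a definite length multiply in
the Floer barcodes of the iterates. They proved that $\hbar$ lies between the
entropy carried by hyperbolic sets and the topological entropy $\htop$, and
deduced from Katok's theorem, \cite{Ka}, that $\hbar=\htop$ on surfaces. \c Cineli
later showed in \cite{Ci} that the equality can fail in dimensions six and higher.
It is conjectured in \cite[Sect.\ 2.3]{CGG} that it nevertheless holds
$C^\infty$-generically in every dimension.

We prove this conjecture (Theorem \ref{thm:A}). In fact, we show that generically
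all of the topological entropy is carried by hyperbolic sets (Theorem
\ref{thm:B}). We also settle the four-dimensional case of the unconditional
equality, by a counterexample (Theorem \ref{thm:D}).

The difficulty is one of smooth dynamics. On a surface, an ergodic measure with
positive entropy has no zero Lyapunov exponents, and this is why Katok's theorem
applies. In higher dimensions such a measure can have a center, i.e., directions
with zero exponents, along which orbits may drift and never close up. A small
perturbation must then produce exponentially many periodic orbits, and the usual
closing techniques are not available in the $C^\infty$-topology. We use the
entropy itself as a substitute. It supplies many orbit segments with almost the
same end-points. After a random perturbation acting on all scales, the choice
among nearby segments can be used to steer an orbit in the center directions.

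To our knowledge, Theorem \ref{thm:A} is the first result giving
$\hbar=\htop$ for a dense set of Hamiltonian diffeomorphisms in dimension greater
than two. Other developments since \cite{CGG} include lower bounds for relative
barcode entropy, \cite{Me}, a comparison with metric entropy, \cite{CGG25}, and
versions for Reeb flows; see the survey \cite{CGGM}. Earlier work on
approximation by horseshoes is discussed in Remark \ref{rmk:earlier}.

Here is the plan of the paper. Section \ref{sec:results} contains the definitions
and the results. In Section \ref{sec:prelim} we collect the tools from smooth
ergodic theory. The random perturbation is constructed and studied in Section
\ref{sec:control}. In Section \ref{sec:horseshoes} we use it to remove zero
exponents and prove Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}. Theorem
\ref{thm:D} is proved in Section \ref{sec:four}.

\section{Key definitions and results}
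\label{sec:results}

\subsection{Definitions}
Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n$. We equip the
group $\Ham(M,\omega)$ of smooth Hamiltonian diffeomorphisms with the
$C^\infty$-topology. It is closed in the group of all diffeomorphisms, \cite{On},
and hence is a Baire space. All logarithms are to base 2.

Assume that $M$ is monotone; as in \cite{CGG}, this includes the symplectically
aspherical case. For a non-degenerate $\varphi\in\Ham(M,\omega)$, let
$b_\eps(\varphi)$ count the bars longer than $\eps$ in the barcode of the Floer
complex of $\varphi$, formed with all free homotopy classes of loops. This number
is at most the number of fixed points. For a degenerate $\varphi$, one takes the
lower limit of $b_\eps$ over non-degenerate maps converging to $\varphi$.

\begin{Definition}[Barcode entropy, \cite{CGG}]
Set
\[
\hbar(\varphi):=\lim_{\eps\searrow0}\,\limsup_{k\to\infty}
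\frac{\log^+b_\eps(\varphi^k)}{k}.
\]
\end{Definition}

\begin{Definition}[Hyperbolic entropy]
For a $C^1$-diffeomorphism $\varphi$ of $M$, let $\hhyp(\varphi)$ be the supremum
of $\htop(\varphi|_K)$ over all compact hyperbolic invariant sets $K$, and zero
if there are none.
\end{Definition}

For $C^2$-maps, Katok's theorem shows that the supremum does not change if $K$ is
required to be a horseshoe. By \cite[Cor.\ A and Thm.\ B]{CGG}, for every
$\varphi\in\Ham(M,\omega)$ with $M$ monotone,
\begin{equation}
\label{eq:CGG}
\hhyp(\varphi)\le\hbar(\varphi)\le\htop(\varphi).
\end{equation}
This is the only substantial Floer-theoretic fact used below.

\subsection{Main results}

\begin{TheoremX}
\label{thm:A}
Let $M$ be a closed monotone symplectic manifold of any dimension. Then
\[
\hbar(\varphi)=\htop(\varphi)
\]
for all $\varphi$ in a $C^\infty$-residual subset of $\Ham(M,\omega)$. Moreover,
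for every $\eps>0$ the inequality $\hbar>\htop-\eps$ holds on a $C^\infty$-open
and dense set.
\end{TheoremX}

By \eqref{eq:CGG}, this is a consequence of the next theorem, where $M$ need not
be monotone.

\begin{TheoremX}
\label{thm:B}
Let $M$ be a closed symplectic manifold. For every $\eps>0$, the set
$\{\hhyp>\htop-\eps\}$ is $C^\infty$-open and dense in $\Ham(M,\omega)$. Hence
$\hhyp=\htop$ on a residual set. The same is true in the group of all smooth
symplectomorphisms of $M$.
\end{TheoremX}

In particular, a generic Hamiltonian diffeomorphism with positive entropy has a
horseshoe. The heart of the matter is a perturbation theorem in finite
smoothness.

\begin{TheoremX}
\label{thm:C}
Let $\varphi$ be a smooth symplectomorphism of a closed symplectic manifold and
let $r\ge3$ be an integer. Every $C^r$-neighborhood of $\varphi$ contains a
$C^r$-symplectomorphism $\psi$ such that
\[
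\hhyp(\psi)=\htop(\psi)
\]
and $\psi$ is a $C^r$-limit of maps $\varphi\circ g$ with $g\in\Ham(M,\omega)$.
\end{TheoremX}

The genericity assumption in Theorem \ref{thm:A} is unnecessary for surfaces,
\cite[Thm.\ C]{CGG}, and necessary in dimensions six and higher, \cite{Ci}. The
following result covers the remaining dimension.

\begin{TheoremX}
\label{thm:D}
There exist a linear symplectic form $\omega$ on $\T^4$ and
$\varphi\in\Ham(\T^4,\omega)$ such that $\htop(\varphi)>0$, while
$b_\eps(\varphi^k)\le16$ for all $k\ge1$ and $\eps>0$. In particular,
$\hbar(\varphi)=0$.
\end{TheoremX}

\subsection{Discussion and further remarks}
Theorem \ref{thm:B} gives generic answers to several other questions and extends
further two-dimensional results from \cite{CGG}.

\begin{Corollary}
Let $M$ be closed and monotone, and let $\varphi\in\Ham(M,\omega)$ belong to the
residual set $\{\hhyp=\htop\}$. Then:
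\begin{itemize}
\item[(i)] the relative barcode entropy satisfies
$\hbar(\varphi;L)\le\hbar(\varphi)$ for every Lagrangian submanifold $L$ as in
\cite[Thm.\ A]{CGG};
\item[(ii)] $\hbar(\varphi^k)=k\hbar(\varphi)$ for all $k\ge1$;
\item[(iii)] $\hbar$ is continuous at $\varphi$ in the $C^\infty$-topology;
\item[(iv)] the exponential growth rate of the volume of the graph of $\varphi^k$
equals $\htop(\varphi)$.
\end{itemize}
\end{Corollary}

\begin{proof}
Part (i) follows from $\hbar(\varphi;L)\le\htop(\varphi)$, \cite[Thm.\ A]{CGG}.
Part (ii) follows from \eqref{eq:CGG} and $\hhyp(\varphi^k)\ge k\hhyp(\varphi)$.
For (iii), use \eqref{eq:CGG} and the facts that $\hhyp$ is lower and $\htop$ is
upper semicontinuous; see Section \ref{sec:facts}. The growth rate in (iv) lies
between $\hbar$ and $\htop$ by \cite[Sect.\ 5.3]{CGG}.
\end{proof}

\begin{Remark}[Idea of the proof of Theorem \ref{thm:C}]
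For each large $j$, cover $M$ by balls of radius $2^{-j}$ and apply in each ball
a tiny random Hamiltonian kick. Let $\psi$ be the resulting map and $\mu$ an
ergodic measure of $\psi$ with positive entropy. Take $k$ to be a large multiple
of $j$. There are many more $\mu$-typical orbit segments of length $k$ than there
are positions of their end-points, even at a precision much finer than the size
of a kick. Hence a typical segment has many companions with the same ends, and
they pass through many different balls.

Suppose that we start with a small error in the center directions. Changing the
kick in any one of these balls would correct the error. A counting argument,
Lemma \ref{lem:switch}, then shows that with overwhelming probability $\psi$
\emph{already} has a correcting segment. This statement does not mention $\mu$,
which is important because $\mu$ depends on the perturbation. Using finer and
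finer scales, we steer an unstable disc onto a typical orbit with exponential
precision, and then follow that orbit until it returns.

We carry this out for the action of $D\psi$ on $TM$. This lets us prescribe a
small non-zero growth rate for a center vector. The result is a measure with
almost the same entropy and with one more positive exponent. After at most $n-1$
such steps Katok's theorem applies.
\end{Remark}

\begin{Remark}[Earlier work]
\label{rmk:earlier}
The closest predecessors of Theorem \ref{thm:B} that we know of, apart from
\cite{Ka}, concern either the $C^1$-topology or a one-dimensional center.
Catalan, \cite{Ca}, proved the approximation of entropy by hyperbolic sets for
$C^1$-generic symplectomorphisms that are not partially hyperbolic; see also
\cite{BCF}. For certain partially hyperbolic maps with one-dimensional center,
non-hyperbolic measures are approximated in entropy in \cite{DGS}, and a
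$C^r$-closing lemma for one-dimensional center is proved in \cite{GS}.

The idea of returning unstable discs to a fixed box by a choice of branch is that
of a blender, \cite{BD}; see \cite{NP} for symplectic blenders. Random
perturbations are used in \cite{MS} and \cite{ACW} to create blenders from
horseshoes of large dimension. Here there is no horseshoe to begin with, and the
entropy may be arbitrarily small. The count of returning orbits in Section
\ref{sec:measure} follows Katok. Lemma \ref{lem:switch} is a continuous relative
of the Satisfiability Coding Lemma of Paturi, Pudl\'ak and Zane, \cite{PPZ}.
\end{Remark}

\begin{Remark}[Open questions]
We do not know if $\hbar=\htop$ on an open and dense set, and we do not treat
Reeb flows. The symplectic form in Theorem \ref{thm:D} is irrational, as in
\cite{Ci}, and we know of no counterexample with a rational form.
\end{Remark}

\section{Preliminaries}
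\label{sec:prelim}

\subsection{Conventions and background}
\label{sec:facts}
Fix a Riemannian metric on $M$. Balls $B(y,\rho)$ are closed, invariant measures
are Borel probability measures, and Lyapunov exponents are counted with
multiplicity. The exponents of a symplectomorphism come in pairs $\pm\lambda$.
Thus an ergodic measure is hyperbolic exactly when it has $n$ positive exponents.
By Ruelle's inequality, it has at least one if its entropy is positive. For a
diffeomorphism $\psi$, write
\[
B_k(y,\gamma)=\{y'\mid\dist(\psi^sy,\psi^sy')\le\gamma\text{ for }0\le s<k\}.
\]
Besides the standard ergodic theorems and the variational principle, we use the
following results.

\begin{itemize}
\item \emph{Katok's theorem}; \cite{Ka}, \cite[Thm.\ 3.3]{ACW}. If $\psi$ is
$C^2$ and $\mu$ is an ergodic hyperbolic measure with $h_\mu(\psi)>0$, then
$\psi$ has horseshoes with entropy arbitrarily close to $h_\mu(\psi)$ or larger.
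In particular, $h_\mu(\psi)\le\hhyp(\psi)$.

\item \emph{Structural stability of hyperbolic sets}; \cite[Thm.\ 18.2.1]{KH}.
It implies that $\hhyp$ is lower semicontinuous in the $C^1$-topology.

\item \emph{Yomdin's theorem}; \cite{Yo}, see also \cite[Sect.\ 1]{Bu}. If
$\psi_i\to\psi$ in $C^r$, then
\begin{equation}
\label{eq:Yomdin}
\limsup_{i\to\infty}\htop(\psi_i)\le\htop(\psi)
+\frac{2\dim M}{r}\log^+\|D\psi\|_{C^0}.
\end{equation}
In particular, $\htop$ is upper semicontinuous in the $C^\infty$-topology.

\item \emph{The Brin--Katok formula}; \cite{BK}. If $\mu$ is ergodic with
positive entropy, then
$\lim_{\gamma\to0}\liminf_{k}-\frac1k\log\mu(B_k(y,\gamma))=h_\mu(\psi)$ for
almost every $y$.

\item \emph{The Ornstein--Weiss theorem}; \cite{OW}, \cite[Sect.\ II.5]{Sh}. Let
$\mu$ be ergodic and $\mathcal Q$ a finite partition. Let $R_l(y)\ge1$ be the
first return time of $y$ to its atom of
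$\bigvee_{0\le s<l}\psi^{-s}\mathcal Q$. Then
$\frac1l\log R_l(y)\to h_\mu(\psi,\mathcal Q)$ almost everywhere.
\end{itemize}

\begin{Lemma}
\label{lem:returns}
Let $\mu$ be an ergodic measure of a $C^1$-diffeomorphism $\psi$ with
$h_\mu(\psi)>0$, and let $b>0$. For almost every $y$ and all sufficiently large
$j$, we have $\dist(\psi^sy,y)>7\cdot2^{-j}$ whenever $0<|s|\le bj$.
\end{Lemma}

\begin{proof}
Let $\mathcal Q$ be the partition generated by a finite cover of $M$ by balls so
small that $h_\mu(\psi,\mathcal Q)>0$. The measure of a ball is a monotone, and
hence almost everywhere differentiable, function of the radius. Thus we can
choose the radii so that the $t$-neighborhood of the union $\Sigma$ of the
boundary spheres has measure $O(t)$. By the Borel--Cantelli lemma, for almost
every $y$ there is $c>0$ with $\dist(\psi^sy,\Sigma)\ge c2^{-s}$ for all $s\ge0$.
Since $\psi$ is Lipschitz, for large $j$ the ball $B(y,7\cdot2^{-j})$ lies in one
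atom of $\bigvee_{0\le s<l}\psi^{-s}\mathcal Q$ with $l\ge c'j$, where $c'>0$ is
a constant. By the Ornstein--Weiss theorem, the return time to this ball grows
exponentially in $j$. The same argument applies to $\psi^{-1}$.
\end{proof}

\subsection{The tangent lift}
Let $N$ be the complement of the zero section in $TM$ and $\pi\colon N\to M$ the
projection. Identify $N$ with $SM\times\R$ by $v\mapsto(v/|v|,\log|v|)$, where
$SM$ is the unit sphere bundle with the Sasaki metric, and give $N$ the product
metric. Then $\pi$ is 1-Lipschitz. The scalings $S_\tau v=2^\tau v$ are
isometries and act cocompactly, so $N$ has bounded geometry.

A $C^3$-diffeomorphism $\psi$ of $M$ lifts to the map $\hpsi=D\psi$ of $N$. This
lift commutes with the scalings, and hence has bounded first and second
derivatives. It induces a map $\bar\psi$ of $SM=N/\R$, and $D\hpsi$ induces a
continuous linear cocycle over $\bar\psi$.

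\begin{Lemma}
\label{lem:exponents}
Let $\nu$ be an ergodic measure of $\psi$ with exponents
$\lambda_1,\dots,\lambda_{2n}$.
\begin{itemize}
\item[(i)] Let $\bar\nu$ be an ergodic measure of $\bar\psi$ projecting to $\nu$
and set $\lambda_*=\int\log|D\psi(v)|\,d\bar\nu$. Then $\lambda_*$ is one of the
$\lambda_i$, and the $4n$ exponents of $D\hpsi$ with respect to $\bar\nu$ are the
numbers $\lambda_i$ and $\lambda_i-\lambda_*$.
\item[(ii)] If some $\lambda_i$ vanishes, there is such a measure $\bar\nu$ with
$\lambda_*=0$.
\end{itemize}
\end{Lemma}

\begin{proof}
By Birkhoff's theorem, $\lambda_*$ is the growth rate of $\bar\nu$-almost every
vector. The bundle $\ker D\pi$ is $D\hpsi$-invariant and the quotient cocycle is
$D\psi$. On $\ker D\pi$ the cocycle is again $D\psi$, but the norm at $v$ is
divided by $|v|$, up to a bounded factor. The spectrum of a block-triangular
cocycle is the union of the spectra of its diagonal blocks. This proves (i).

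For (ii), let $E^0$ be the Oseledets bundle of the zero exponent. Push $\nu$
forward by a measurable unit section of $E^0$, average along $\bar\psi$, and pass
to a weak limit. The limit is invariant and projects to $\nu$. It is carried by
$E^0$, since by Lusin's theorem $E^0$ is continuous on compact sets of measure
arbitrarily close to one. Almost every ergodic component is as required.
\end{proof}

\subsection{Frames and discs}
\label{sec:discs}
Fix an integer $0<m<4n$ and numbers $0<3\delta\le\lambda$. Write
$\R^{4n}=\R^m\times\R^{4n-m}$, and let $\|w\|$ be the maximum of the Euclidean
norms of the components $w^u$ and $w^c$. Denote by $\CD$ the set of
block-diagonal matrices $A=\operatorname{diag}(A^u,A^c)$ with
\[
\|(A^u)^{-1}\|\le2^{-2\lambda},\qquad\|A^c\|\le2^{\delta}.
\]

A \emph{frame} is a pair $\bp=(p,L)$, where $p\in N$ and
$L\colon\R^{4n}\to T_pN$ is a linear isomorphism. Its \emph{distortion} is
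$\max(\|L\|,\|L^{-1}\|)$ and its chart is $\Phi_\bp=\exp_p\circ L$. We only use
charts on balls that $L$ maps into a fixed small ball of $T_pN$, on which $\exp_p$
distorts lengths by a factor of at most 2. The scalings act on frames. When
$\hpsi(p)$ is close to the base point of $\bq$, we have the \emph{transition map}
$f_{\bp\bq}=\Phi_\bq^{-1}\circ\hpsi\circ\Phi_\bp$. If both distortions are at
most $\ell$, then
\begin{equation}
\label{eq:second}
\|D^2f_{\bp\bq}\|=O(\ell^3).
\end{equation}

We use the \emph{Oseledets--Pesin reduction theorem}, \cite[Thm.\ S.2.10 and
Lemma S.2.12]{KH}, in the following form. Let $\bar\mu$ be an ergodic measure of
$\bar\psi$ for which $m$ exponents of $D\hpsi$ are at least $3\lambda$ and the
others are non-positive. Over an invariant set of full measure, there is a
measurable field of frames $\bp(v)=(v,L(v))$, equivariant under scalings, and a
measurable scaling-invariant function $\ell(v)$ bounding the distortion, such
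that
\begin{equation}
\label{eq:Pesin}
L(\hpsi v)^{-1}D\hpsi\,L(v)\in\CD
\quad\text{and}\quad
\ell(\hpsi^sv)\le2^{\delta|s|}\ell(v)\ \text{ for all }s\in\Z.
\end{equation}

A \emph{graph of radius $R$} is the graph of a $C^1$-map $g$ from the $R$-ball in
$\R^m$ to $\R^{4n-m}$ with $\|Dg\|\le1$ and $|g(0)|\le R$. Its image under
$\Phi_\bp$ is a \emph{disc of radius $R$ in $\bp$}, and $|g(0)|$ is the
\emph{offset} of the disc. For discs $\Gamma$ in $\bp$ and $\Gamma'$ in $\bq$, we
write
\[
\Gamma\xrightarrow{k}\Gamma'
\]
if $\Gamma'\subset\hpsi^k(\Gamma)$ and $D\hpsi^k$ expands the vectors tangent to
$\hpsi^{-k}(\Gamma')$ at least by the factor $2^{\lambda k}$, in the norms given
by the two charts. These relations can be composed, and $\Gamma'$ can be replaced
by a concentric disc of smaller radius. We need the usual graph transform, with
an estimate for the offset.

\begin{Lemma}
\label{lem:graph}
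There is $\sigma=\sigma(\lambda,\delta)\in(0,1/3]$ with the following property.
Let $f$ be a $C^1$-map from the ball $\|w\|\le2R$ to $\R^{4n}$ with
$\|Df-A\|\le\sigma$ for some $A\in\CD$. Assume that $|e|\le R$ and
\[
\|f(0,e)-(0,e')\|\le\Delta\le\sigma R.
\]
Then the image of any graph of radius $R$, given by $g$, contains the graph of a
$C^1$-map $g'$ on the $2^\lambda R$-ball with $\|Dg'\|\le1$ and
\[
|g'(0)-e'|\le2^{2\delta}|g(0)-e|+2\Delta.
\]
Moreover, $Df$ expands the vectors tangent to the graph of $g$ at least by
$2^\lambda$.
\end{Lemma}

\begin{proof}
Choose $\sigma$ with $2^{2\lambda}-4\sigma\ge2^\lambda$ and
$2^\delta+2\sigma\le2^{2\delta}$. Set $\Theta(x)=f^u(x,g(x))$. Then
$\|D\Theta-A^u\|\le\sigma$. Hence $\Theta$ is injective, expands by at least
$2^{2\lambda}-\sigma$, and its image contains the ball of radius
$(2^{2\lambda}-\sigma)R$ about $\Theta(0)$. Furthermore,
\[
|\Theta(0)|\le\Delta+\sigma|g(0)-e|\le3\sigma R,
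\]
so the image contains the $2^\lambda R$-ball about the origin. On this ball
define $g'$ by $g'(\Theta(x))=f^c(x,g(x))$. Then
$\|Dg'\|\le(2^\delta+\sigma)/(2^{2\lambda}-\sigma)\le1$ and
\[
|g'(0)-e'|\le|\Theta(0)|+|f^c(0,g(0))-e'|
\le2\Delta+(2^\delta+2\sigma)|g(0)-e|.\qedhere
\]
\end{proof}

\section{From random perturbations to control}
\label{sec:control}
In this section $\varphi$ and $r\ge3$ are as in Theorem \ref{thm:C}. The
constants implicit in $O(\cdot)$ depend only on $\varphi$, $r$ and the auxiliary
choices made on $M$.

\subsection{The perturbation}
Set
\[
a=r+2n+3,\qquad\rho_j=2^{-j},\qquad\eta_j=\rho_j^a.
\]
We drop the index $j$ when it is clear from the context. For each integer
$j\ge j_{\min}$, where $j_{\min}$ is large, choose a maximal $\rho_j$-separated
set $Z_j\subset M$. Its points are the \emph{sites of level $j$}, and sites of
different levels are regarded as distinct. There are $O(\rho^{-2n})$ sites of
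level $j$, every point of $M$ is within $\rho$ of one of them, and a ball of
radius $6\rho$ contains $O(1)$ of them.

Translating the charts of a finite Darboux atlas, we obtain uniformly bounded
Darboux charts $\Psi_z$ centered at the sites. Let $d=2n^2+3n$ and equip $\R^d$
with the maximum norm. For $\zeta\in\R^d$, let $P_\zeta$ be the polynomial on
$\R^{2n}$ of degree at most two, without constant term, with coefficient vector
$\zeta$. Fix a smooth function $\chi$ equal to 1 on $[0,3]$ and to 0 on
$[4,\infty)$.

A \emph{parameter} is a family $\xi=(\xi_z)$ of vectors in $\R^d$ indexed by all
sites. For $z\in Z_j$, let $[\xi_z]$ be the nearest-point projection of $\xi_z$
to the cube $[-j^2,j^2]^d$. The \emph{kick} $g_z$ is the time-one map of the
Hamiltonian
\[
H_z=\eta\,\chi\big(\dist(z,\cdot)/\rho\big)\cdot P_{[\xi_z]}\circ\Psi_z .
\]
It is supported in $B(z,4\rho)$, and $\|H_z\|_{C^s}=O(j^2\eta\rho^{-s})$ for
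$s\le r+2$. Enumerate the sites as $z_1,z_2,\dots$ so that the level is
non-decreasing, and set
\begin{equation}
\label{eq:psi}
\psi_\xi=\lim_{i\to\infty}\varphi\circ g_{z_1}\circ\dots\circ g_{z_i}.
\end{equation}
Thus the finer kicks act first.

The $C^{r+2}$-norms of the Hamiltonians of level $j$ add up to $O(j^2\rho_j)$. By
Gronwall's inequality, all finite compositions of distinct kicks, and their
inverses, are within $O(j_{\min}^22^{-j_{\min}})$ of the identity in $C^{r+1}$.
Hence the limit \eqref{eq:psi} exists in $C^r$, uniformly in $\xi$. It is a
$C^r$-symplectomorphism depending continuously on $\xi$, and it lies in any
prescribed $C^r$-neighborhood of $\varphi$ once $j_{\min}$ is large.

All the kicks of levels $\ge j$ together move a point by
$O(j^2\rho^{r+2})\le\rho/10$. This gives the \emph{locality property}:
\begin{equation}
\label{eq:local}
\psi_\xi|_{B(y,\rho)}\text{ does not depend on $\xi_z$ if $z\in Z_j$ and }
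\dist(y,z)>6\rho .
\end{equation}

Write $\xi+\zeta_z$ for the parameter obtained by adding $\zeta\in\R^d$ to
$\xi_z$. The next lemma says that a change of one kick can cancel any
sufficiently small displacement in $N$.

\begin{Lemma}
\label{lem:kick}
Let $j$ be large, $z\in Z_j$ and $|\xi_z|\le j^2-1$. Let $p,p'\in N$ satisfy
$\pi p\in B(z,\rho)$ and $\dist(p,p')\le\eta/j$. Then there is $\zeta^0\in\R^d$
with $|\zeta^0|\le1/2$ such that, for all $\zeta\in[-1,1]^d$,
\[
\dist\big(\hpsi_{\xi+\zeta_z}(p'),\hpsi_\xi(p)\big)
=O\big(\eta(|\zeta-\zeta^0|+\rho)\big).
\]
Moreover, $\hpsi_{\xi+\zeta_z}$ and $\hpsi_\xi$ are $O(\rho^2)$-close in $C^1$.
\end{Lemma}

\begin{proof}
Write $\psi_\xi=\psi_+\circ g_z\circ\psi_-$. The maps $\psi_\pm$ do not depend on
$\xi_z$ and are uniformly bounded in $C^3$, and $\psi_-$ moves points by at most
$\rho/10$. The last assertion follows, since
$\|H_z\|_{C^3}=O(j^2\eta\rho^{-3})=O(\rho^2)$.

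Set $q=\hpsi_-(p)$ and $q'=\hpsi_-(p')$. After scaling, we may assume that $q$ is
a unit vector. Use the coordinates $(w,v)$ on $TM$ induced by $\Psi_z$. Over
$B(z,3\rho)$, the lifted flow of $H_z$ is generated by $\eta Y_{\xi_z}$, where
\[
Y_\zeta(w,v)=(c_\zeta+C_\zeta w,\,C_\zeta v)
\]
and $\zeta\mapsto(c_\zeta,C_\zeta)$ is a linear isomorphism
$\R^d\to\R^{2n}\oplus\mathfrak{sp}(2n)$. The trajectories of $q$ and $q'$ stay
over this ball. Therefore, the image of $q'$ under the modified kick and the
image of $q$ under the original one differ by
\[
q'-q+\eta Y_\zeta(q)+O(j^4\eta^2).
\]
Since $\mathfrak{sp}(2n)\,v=\R^{2n}$ for $v\ne0$, the linear map
$\zeta\mapsto Y_\zeta(q)$ is onto $\R^{4n}$ and has a uniformly bounded right
inverse. Choose $\zeta^0=O(1/j)$ with $\eta Y_{\zeta^0}(q)=q-q'$, and apply
$\hpsi_+$.
\end{proof}

From now on $\xi$ is random: \emph{all real coordinates of all $\xi_z$ are
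independent, with density $e^{-|t|}/2$}. By the Borel--Cantelli lemma, almost
surely
\begin{equation}
\label{eq:tame}
|\xi_z|\le j^2-1\quad\text{for all $z\in Z_j$ and all sufficiently large $j$.}
\end{equation}

\subsection{A switching lemma}
The following lemma concerns an event that can always be certified by a few
variables. It says that the event is unlikely to fail at a point where changing
any one of many variables would bring it about.

\begin{Lemma}
\label{lem:switch}
Let $Z$ be a finite set and let $\xi=(\xi_z)_{z\in Z}$ be distributed as above.
For each $U\subset Z$ with $|U|\le K$, let $E_U$ be a Borel event depending only
on the $\xi_z$ with $z\in U$. Set $E=\bigcup E_U$ and fix $\beta>0$. Call $z$
\emph{critical} for $\xi$ if, for some $U$, we have $\xi+\zeta_z\in E_U$ for a
proportion at least $\beta$ of all $\zeta\in[-1,1]^d$. Let $l$ and $s$ be
positive integers with $l\ge2s^2K$. Then
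\[
\mathbb P\big(\xi\notin E\text{ and $\xi$ has at least $l$ critical sites}\big)
\le2\left(\frac{e^dKs}{l\beta}\right)^s .
\]
\end{Lemma}

\begin{proof}
Let $\mathcal F(\xi)=\{U\mid\xi\in E_U\}$. A \emph{transversal} of a family of
sets is a set meeting all of its members. The family $\mathcal F(\xi)$ has at
most $K^s$ inclusion-minimal transversals of size $s$. Indeed, each of them can
be built in $s$ steps by taking the first member of the family that has not been
met so far and adding one of its elements. Thus, if $\mathcal T_I$ is the event
that $I$ is a minimal transversal of $\mathcal F(\xi)$, then
\[
\sum_{|I|=s}\mathbb P(\mathcal T_I)\le K^s .
\]
For $I\subset Z$, let $\xi^I$ be obtained by adding to the $\xi_z$ with $z\in I$
independent vectors, uniformly distributed in $[-1,1]^d$ and independent of
$\xi$. Shifting one real coordinate by at most 1 changes the density by a factor
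of at most $e$. Hence
\begin{equation}
\label{eq:upper}
\sum_{|I|=s}\mathbb P(\xi^I\in\mathcal T_I)\le e^{ds}K^s .
\end{equation}

Now fix $\xi\notin E$ with $l$ chosen critical sites, and for each of them a set
$U_z$ as in the definition. Since $\xi\notin E_{U_z}$, we have $z\in U_z$. Call a
set $I$ of $s$ chosen sites \emph{separated} if $U_z\cap I=\{z\}$ for all
$z\in I$. In a uniformly random $s$-tuple of chosen sites, the probability that
the entry in some position lies in the set $U_z$ of the entry in another position
is at most $s^2K/l\le1/2$. Therefore, there are at least $l^s/(2\,s!)$ separated
sets.

Let $I$ be separated. With probability at least $\beta^s$ over the added vectors,
$\xi^I\in E_{U_z}$ for all $z\in I$. In this case $I$ is a minimal transversal of
$\mathcal F(\xi^I)$. It is a transversal because $\xi^I\in E_U$ and
$U\cap I=\emptyset$ would imply $\xi\in E$. It is minimal because
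$U_z\cap I=\{z\}$. Thus the left-hand side of \eqref{eq:upper} is at least
$l^s\beta^s/(2\,s!)$ times the probability in question.
\end{proof}

\subsection{Control}
Fix $m$, $\lambda$, $\delta$ as in Section \ref{sec:discs} and
$0<\theta\le1/100$. Set
\[
Q=Q_j=\rho_j^{-\theta}.
\]
A frame $(p,L)$ is \emph{$j$-bounded} if its distortion is at most $Q$ and
$\big|\log|p|\big|\le j^3$. Two frames $(p,L)$ and $(p',L')$ are
\emph{$j$-close} if $\dist(p,p')\le\eta^2$ and $L$, $L'$ differ by at most
$\eta^2$ after parallel transport along the shortest geodesic. The $j$-bounded
frames can be partitioned into at most $2^{C_1j}$ Borel \emph{classes} of
mutually $j$-close frames, where $C_1$ depends only on $M$ and $r$. We fix such a
partition for each $j$.

A \emph{segment} of level $j$ and length $k$ for $\psi=\psi_\xi$ is a sequence of
$j$-bounded frames $\bp_s=(p_s,L_s)$, $0\le s\le k$, with
\[
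p_{s+1}=\hpsi(p_s)\quad\text{and}\quad L_{s+1}^{-1}D\hpsi\,L_s\in\CD .
\]
A site $z\in Z_j$ is \emph{free} for the segment if $\dist(\pi p_t,z)\le\rho$ for
some $t<k$, and $\dist(\pi p_s,z)>6\rho$ for all $s\ne t$.

\begin{Definition}
A pair $(\bp,\bq)$ of $j$-bounded frames is \emph{$(j,k)$-rich} if at least
$Q^{8d+1}$ sites of level $j$ have the following property: the site is free for
some segment of level $j$ and length $k$ whose first frame is $j$-close to $\bp$
and whose last frame is $j$-close to $\bq$.
\end{Definition}

\begin{Proposition}[Control]
\label{prop:control}
For almost every $\xi$ and all sufficiently large $j$, the following holds for
$\psi_\xi$. Let $k\le j^2$ satisfy $2^{2\delta k}\le Q$, and let $(\bp,\bq)$ be a
$(j,k)$-rich pair. Then for every disc $\Gamma$ in $\bp$ of radius $\eta$ and
offset at most $\eta Q^{-3}$, there is a disc $\Gamma'$ in $\bq$ of radius $\eta$
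and offset at most $\eta Q^{-4}$ such that $\Gamma\xrightarrow{k}\Gamma'$.
\end{Proposition}

\begin{proof}
Throughout the proof $j$ is large. We consider transition maps between
$j$-bounded frames on the ball $\|w\|\le2\eta$. By \eqref{eq:second}, the
derivative of such a map varies by $O(Q^3\eta)$ on this ball. Replacing one of
the frames by a $j$-close one changes the map by $O(Q^4\eta^2)$ in $C^1$. Since
$\eta\le\rho^8$ and $\rho\le Q^{-100}$, the first quantity is negligible compared
to $\rho$, and the second is negligible compared to both $\rho$ and
$\eta Q^{-6}$.

\smallskip\noindent\emph{Step 1: Chains.}
A \emph{chain} of length $k$ from $(\bp_0,e_0)$ to $\bp_k$ consists of
$j$-bounded frames $\bp_0,\dots,\bp_k$, matrices $A_0,\dots,A_{k-1}\in\CD$, and
vectors $e_0,\dots,e_k\in\R^{4n-m}$ with $|e_s|\le\eta/2$ and $e_k=0$, subject to
the following conditions. For all $s<k$ we have
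$\dist(\hpsi p_s,p_{s+1})\le\rho$, and the transition maps
$f_s=f_{\bp_s\bp_{s+1}}$ satisfy
\begin{equation}
\label{eq:chain}
\|Df_s(0)-A_s\|\le\rho,\qquad
\|f_s(0,e_s)-(0,e_{s+1})\|\le\eta Q^{-6}.
\end{equation}
The \emph{support} of the chain is the set of sites of level $j$ within $6\rho$
of some $\pi p_s$ with $s<k$. It has at most $K=O(j^2)$ elements.

Choose one frame in each class, and an $\eta^2$-net of cardinality $2^{O(j)}$ in
the ball $|e|\le\eta Q^{-3}$. A \emph{task} is a quadruple $(k,\bp',e',\bq')$,
where $k\le j^2$, the frames $\bp'$ and $\bq'$ are among the chosen ones, and
$e'$ is in the net. There are $2^{O(j)}$ tasks.

Given a task and $U\subset Z_j$, let $E_U$ be the event that $\psi_\xi$ has a
chain of length $k$ from $(\bp',e')$ to $\bq'$ with support $U$. This event is
Borel, because the pairs formed by a truncated parameter $([\xi_z])$ and such a
chain make up a $\sigma$-compact set. Condition on all $\xi_z$ of levels other
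than $j$. Then, by \eqref{eq:local}, $E_U$ depends only on the $\xi_z$ with
$z\in U$. Apply Lemma \ref{lem:switch} with
\[
\beta=Q^{-8d},\qquad l=\lceil Q^{8d+1}\rceil,\qquad s=j .
\]
The resulting bound is $2\big(O(j^3)/Q\big)^j\le2^{-\theta j^2/2}$. It is
summable over all tasks and all $j$. Hence, almost surely, for all large $j$
condition \eqref{eq:tame} holds and
\begin{itemize}
\item[$(*)$] every task with at least $l$ critical sites is realized by a chain
for $\psi_\xi$.
\end{itemize}

\smallskip\noindent\emph{Step 2: Free sites are critical.}
Fix such $\xi$ and $j$, and let $k$, $\bp$, $\bq$ and $\Gamma$ be as in the
statement. Let $g$ be the map defining $\Gamma$. Take the task $(k,\bp',e',\bq')$
with $\bp'$ and $\bq'$ in the classes of $\bp$ and $\bq$, and with
$|g(0)-e'|\le\eta^2$. Let $z$ be free, at time $t$, for a segment
$\bp_0,\dots,\bp_k$ whose ends are $j$-close to $\bp$ and $\bq$. We claim that
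$z$ is critical for this task.

The transition maps of the segment satisfy $f_s(0)=0$ and $A_s:=Df_s(0)\in\CD$.
Set
\[
e_s=A^c_{s-1}\cdots A^c_0\,e'\ \text{ for }s\le t,\qquad e_s=0\ \text{ for }s>t.
\]
Then $|e_s|\le2^{\delta k}\eta Q^{-3}\le\eta Q^{-2}$. For $s\ne t$, by
\eqref{eq:second},
\[
\|f_s(0,e_s)-(0,e_{s+1})\|=O(Q^3\eta^2).
\]
The point $p'=\Phi_{\bp_t}(0,e_t)$ is within $\eta/Q\le\eta/j$ of $p_t$. Let
$\zeta^0$ be given by Lemma \ref{lem:kick} for $p_t$ and $p'$, and replace $\xi$
by $\xi+\zeta_z$ with $|\zeta-\zeta^0|\le Q^{-8}$. Since $z$ is free,
\eqref{eq:local} shows that the maps $f_s$ with $s\ne t$ do not change. By Lemma
\ref{lem:kick}, the new map $f_t$ satisfies
\[
\dist(\hpsi_{\xi+\zeta_z}p_t,p_{t+1})=O(\rho^2),\quad
\|f_t(0,e_t)\|=O(\eta Q^{-7}),\quad
\|Df_t(0)-A_t\|=O(Q^2\rho^2).
\]
Now replace $\bp_0$ by $\bp$ and then by $\bp'$, and replace $\bp_k$ by $\bq$ and
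then by $\bq'$. The additional errors are negligible, and we obtain a chain for
$\psi_{\xi+\zeta_z}$ from $(\bp',e')$ to $\bq'$. Its support does not depend on
$\zeta$. The allowed vectors $\zeta$ fill a proportion $Q^{-8d}$ of $[-1,1]^d$.
This proves the claim.

\smallskip\noindent\emph{Step 3: Moving the disc.}
By richness, Step 2 and $(*)$, the map $\psi_\xi$ itself has a chain of length
$k$ from $(\bp',e')$ to $\bq'$. Replace its end frames by $\bp$ and $\bq$. Then
\eqref{eq:chain} holds with the right-hand sides doubled, and
$\|Df_s-A_s\|\le3\rho\le\sigma$ on the ball $\|w\|\le2\eta$. Starting with
$g_0=g$, apply Lemma \ref{lem:graph} repeatedly with $R=\eta$ and
$\Delta=2\eta Q^{-6}$, each time restricting the new graph to radius $\eta$. The
resulting maps $g_s$ satisfy
\[
|g_s(0)-e_s|\le2^{2\delta k}\big(\eta^2+4k\eta Q^{-6}\big)\le\eta Q^{-4}.
\]
In particular, $|g_s(0)|\le\eta$, so the lemma applies at every step. Since
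$e_k=0$, the graph of $g_k$ gives the required disc.
\end{proof}

\section{From zero exponents to horseshoes}
\label{sec:horseshoes}
Fix a parameter $\xi$ for which the conclusion of Proposition \ref{prop:control}
holds for all $m$ and all rational $\lambda$, $\delta$ and $\theta$. Almost every
$\xi$ has this property. Set $\psi=\psi_\xi$. The goal of Sections
\ref{sec:constants}--\ref{sec:measure} is the following result.

\begin{Theorem}
\label{thm:step}
Let $\mu$ be an ergodic measure of $\psi$ with entropy $h>0$ and with $u<n$
positive exponents. For every $0<\eps\le h/10$, the map $\psi$ has an ergodic
measure with entropy at least $h-4\eps$ and with at least $u+1$ positive
exponents.
\end{Theorem}

\subsection{Choice of constants}
\label{sec:constants}
We have $u\ge1$, and zero is an exponent of $\mu$. By Lemma
\ref{lem:exponents}, $\mu$ lifts to an ergodic measure $\bar\mu$ on $SM$ with
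$\lambda_*=0$, and $D\hpsi$ has exactly $m:=2u$ positive exponents with respect
to $\bar\mu$. Choose a rational $\lambda>0$ such that all of them are at least
$3\lambda$.

By the Brin--Katok formula, there are $\gamma>0$, an integer $k_1$ and a Borel
set $G\subset M$ with $\mu(G)>0$ such that
\begin{equation}
\label{eq:BK}
\mu\big(B_k(y,\gamma)\big)\le2^{-(h-\eps)k}
\quad\text{for all $y\in G$ and $k\ge k_1$.}
\end{equation}
Fix a finite Borel partition $\CP$ of $M$ into sets of diameter at most $\gamma$,
and a Lipschitz constant $\Lambda\ge2$ for $\psi$. Choose, in this order, a
number $\alpha>0$, a rational $\theta>0$, an integer $b\ge1$ and a rational
$\delta>0$ so that
\begin{gather}
\alpha\le1/6,\qquad3\alpha\log(2|\CP|)\le\eps,\qquad12a\alpha\le\lambda,
\label{eq:alpha}\\
\theta\le1/100,\qquad3(8d+1)\theta\log\Lambda\le h/20,\qquad hb>16C_1,
\label{eq:theta}\\
3\delta\le\lambda,\qquad3\delta\le\theta\alpha/\bar b,
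\qquad\text{where }\bar b:=(2a+2)b/\theta .
\label{eq:delta}
\end{gather}
In particular, $2\delta b\le\delta(\bar b+b)<\theta$. Let $\bp(v)$ and $\ell(v)$
be as in \eqref{eq:Pesin}. We regard $SM$ as the subset of unit vectors in $N$.

\subsection{Typical orbits are rich}

\begin{Lemma}
\label{lem:rich}
There are Borel sets $X_j\subset SM$ such that $\bar\mu$-almost every $x$ lies in
$X_j$ for all large $j$, and for every $x\in X_j$ and every integer
$0\le t\le\bar bj$ the pair
\[
\big(\bp(\hpsi^tx),\,\bp(\hpsi^{t+bj}x)\big)
\]
is $(j,bj)$-rich.
\end{Lemma}

\begin{proof}
Put $k=bj$. By Lemma \ref{lem:returns}, there is a set $G'$ with
$\mu(G')>1-\alpha$ on which the conclusion of that lemma holds for all $j$ above
a common threshold. Given $j$, $t$ and $x$, write $y_s=\pi\hpsi^{t+s}x$. Let
$X_{j,t}$ be the set of $x$ such that
\begin{itemize}
\item[(a)] the frames $\bp(\hpsi^{t+s}x)$, $0\le s\le k$, are $j$-bounded, and
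hence form a segment;
\item[(b)] $y_s\in G$ for some $0\le s\le k/2$;
\item[(c)] $y_s\in G'$ for all but at most $\alpha k$ times $s\in[0,k)$.
\end{itemize}
Almost every $x$ lies in $X_{j,t}$ for all large $j$ and all $t\le\bar bj$.
Indeed, the distortions in (a) are at most $\ell(x)2^{\delta(\bar b+b)j}\le Q$
and $\log|\hpsi^{t+s}x|=O(j)$. Conditions (b) and (c) follow from Birkhoff's
theorem, as the windows have length proportional to $j$ and end before the time
$(\bar b+b)j$.

Let $j$ be large. By (b), \eqref{eq:BK} and the invariance of $\mu$,
\begin{equation}
\label{eq:ball}
\mu\big(B_k(y_0,\gamma)\big)\le2^{-(h-\eps)k/2}\le2^{-hk/4}.
\end{equation}
If $y_s\in G'$ and $s<k$, then every site within $\rho$ of $y_s$ is free for the
segment in (a).

Partition $X_{j,t}$ into at most $2^{2C_1j}$ pieces according to the classes of
the two end frames. For a piece $W$, let $Z(W)\subset Z_j$ be the set of sites
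that are free for the segment of some $x\in W$. If $|Z(W)|\ge Q^{8d+1}$, then the
pair in the lemma is rich for every $x\in W$. Otherwise we call $W$ \emph{poor}.

We claim that a poor piece has measure at most $2^{-hk/8}$. Let
$l=\lceil j/(2\log\Lambda)\rceil$. Encode $x\in W$ by a word, starting from
$s=0$, as follows. If $y_s\in G'$, write down a site within $\rho$ of $y_s$ and
increase $s$ by $l$; this site is in $Z(W)$. If $y_s\notin G'$, write down the
atom of $\CP$ containing $y_s$ and increase $s$ by 1. Stop when $s\ge k$.

The word has at most $n_1=3b\log\Lambda\ge k/l+1$ letters of the first kind and
at most $n_2=\alpha k$ letters of the second. By \eqref{eq:alpha} and
\eqref{eq:theta}, the number of possible words is at most
\[
2^{n_1+n_2+1}\,Q^{(8d+1)n_1}\,|\CP|^{n_2}
\le2^{n_1+1}\,2^{hk/20}\,2^{hk/30}\le2^{hk/8}.
\]
We have $2\rho\Lambda^{l-1}\le2\rho^{1/2}\le\gamma$. Hence, if $x$ and $x'$ have
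the same word, then $y'_0\in B_k(y_0,\gamma)$. By \eqref{eq:ball} and invariance,
the points with a given word lie in a set of $\bar\mu$-measure at most
$2^{-hk/4}$. This proves the claim.

The total measure of the poor pieces of level $j$, over all $t$, is therefore at
most $(\bar bj+1)2^{2C_1j-hbj/8}$. By \eqref{eq:theta}, this is summable in $j$.
Let $X_j$ be the set of points that, for every $t\le\bar bj$, lie in a piece of
$X_{j,t}$ which is not poor. The lemma follows from the Borel--Cantelli lemma.
\end{proof}

\subsection{Returning discs}
\label{sec:loops}
Choose $\ell_0$, a large integer $j_0$ and a Borel set $V\subset SM$ with
$\bar\mu(V)>0$ such that
\begin{itemize}
\item $\pi V\subset G$, $\ \ell\le\ell_0$ on $V$, and $V\subset X_j$ for all
$j\ge j_0$;
\item $T^{-1}\log|\hpsi^Tx|\to0$ as $T\to\infty$, uniformly in $x\in V$.
\end{itemize}
The last condition can be met by Egorov's theorem, since $\lambda_*=0$. We may
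increase $j_0$ without changing $V$ or $\ell_0$. Thus we may assume that
Proposition \ref{prop:control} holds for all $j\ge j_0$, that $j_0\ge\bar b$, and
that $\ell_0^3\eta_{j_0}$ is as small as needed below. In particular,
$2\ell_0\eta_{j_0}\le\min(\gamma/4,1)$. Call a disc \emph{admissible} if its
radius is $\eta_{j_0}$ and its offset is at most $\eta_{j_0}Q_{j_0}^{-3}$.

Define levels $j_i$ and times $t_i$ by $t_0=0$ and
\[
j_{i+1}=j_i+\left\lfloor\frac{\theta j_i}{a+1}\right\rfloor,
\qquad t_{i+1}=t_i+bj_i .
\]
Then $\big(1+\theta/(2a+2)\big)j_i\le j_{i+1}\le2j_i$, and summing a geometric
series gives $t_i\le\bar bj_i$. Moreover, $(a+3\theta)(j_{i+1}-j_i)\le\theta j_i$,
that is,
\begin{equation}
\label{eq:next}
\eta_{j_i}Q_{j_i}^{-4}\le\eta_{j_{i+1}}Q_{j_{i+1}}^{-3}.
\end{equation}

For a large integer $T$, let $J$ be the least index with $t_J\ge\alpha T$. Since
$t_{i+1}\le3t_i$ for $i\ge1$, we have
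\begin{equation}
\label{eq:J}
t_J\le3\alpha T\le T/2\quad\text{and}\quad
\alpha T/\bar b\le j_J\le6\alpha T .
\end{equation}
Together with \eqref{eq:alpha} and \eqref{eq:delta}, this gives, for large $T$,
\begin{equation}
\label{eq:sizes}
Q_{j_J}\ge2^{3\delta T},\qquad
2^{-\lambda T/2}\le\eta_{j_J}\le2^{-3\delta T}\eta_{j_0}.
\end{equation}

\begin{Lemma}
\label{lem:loop}
After replacing $V$ by a subset of positive measure, there is $\kappa>0$ such
that the following holds for all large $T$. Let $x,x'\in V$ and $\tau\in\R$
satisfy
\[
\bar\psi^Tx\in V\quad\text{and}\quad\big|\tau-\log|\hpsi^Tx|\big|\le\kappa .
\]
Then for every admissible disc $\Gamma$ in $\bp(x)$ there is an admissible disc
$\Gamma'$ in $\bp(x')$ such that $\Gamma\xrightarrow{T}S_\tau\Gamma'$ and
\begin{equation}
\label{eq:shadow}
\dist(\hpsi^sp,\hpsi^sx)\le\gamma/4\quad\text{for all }
p\in\hpsi^{-T}(S_\tau\Gamma')\text{ and }t_J\le s<T .
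\end{equation}
\end{Lemma}

\begin{proof}
We first steer the disc. By Lemma \ref{lem:rich}, the frames at $\hpsi^{t_i}x$
and $\hpsi^{t_{i+1}}x$ form a $(j_i,bj_i)$-rich pair for every $i$. Also,
$bj_i\le j_i^2$ and $2^{2\delta bj_i}\le Q_{j_i}$. Apply Proposition
\ref{prop:control} for $i=0,\dots,J-1$, each time reducing the radius to
$\eta_{j_{i+1}}$ and using \eqref{eq:next}. We obtain a disc $\Gamma_{t_J}$ in
$\bp(\hpsi^{t_J}x)$ of radius $\eta_{j_J}$ and offset at most
$\eta_{j_J}Q_{j_J}^{-3}$, with $\Gamma\xrightarrow{t_J}\Gamma_{t_J}$.

From then on we simply follow the orbit of $x$. For $t_J\le s\le T$, set
\[
R_s=\max\big(\eta_{j_J},\,2^{-\lambda(T-s)}\eta_{j_0}\big).
\]
By \eqref{eq:J}, \eqref{eq:sizes} and $3\delta\le\lambda$,
\[
R_{t_J}=\eta_{j_J},\quad R_T=\eta_{j_0},\quad R_{s+1}\le2^\lambda R_s,\quad
2^{3\delta(T-s)}R_s\le\eta_{j_0}.
\]
Since $\bar\psi^Tx\in V$, we have $\ell(\hpsi^sx)\le\ell_02^{\delta(T-s)}$. The
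transition map $f_s$ from $\bp(\hpsi^sx)$ to $\bp(\hpsi^{s+1}x)$ fixes the
origin, and $Df_s(0)\in\CD$. By \eqref{eq:second}, on the ball of radius $2R_s$,
\[
\|Df_s-Df_s(0)\|=O(\ell_0^3\eta_{j_0})\le\sigma/2 .
\]
Apply Lemma \ref{lem:graph} with $e=e'=0$ and $\Delta=0$. We obtain discs
$\Gamma_s$ in $\bp(\hpsi^sx)$ of radius $R_s$, for $t_J\le s<T$, with
$\Gamma_{s-1}\xrightarrow{1}\Gamma_s$ when $s>t_J$. By \eqref{eq:sizes}, their
offsets are at most $2^{2\delta T}\eta_{j_J}Q_{j_J}^{-3}\le\eta_{j_J}\le R_s$.
The disc $\Gamma_s$ lies within
$2\ell_02^{\delta(T-s)}R_s\le2\ell_0\eta_{j_0}\le\gamma/4$ of $\hpsi^sx$, which
will give \eqref{eq:shadow}.

In the last step, replace the target frame $\bp(\hpsi^Tx)$ by $S_\tau\bp(x')$.
The two frames involved in $f_{T-1}$ have distortion at most $2^\delta\ell_0$.
Partitioning the space of frames into countably many small sets, we can shrink
$V$ so that all the frames $\bp(v)$, $v\in V$, are as close to each other as we
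wish. Hence we can choose $V$ and $\kappa$, independently of $T$, so that the
replacement changes $f_{T-1}$ in $C^1$ by at most
\[
\Delta=2^{-\lambda}\sigma\,\eta_{j_0}Q_{j_0}^{-3}
\le\min(\sigma/2,\,\sigma R_{T-1}).
\]
Lemma \ref{lem:graph} now gives a disc in $S_\tau\bp(x')$ of radius $\eta_{j_0}$
and offset at most $2^{2\delta}\eta_{j_J}+2\Delta$. Since $\sigma\le1/3$ and
$\eta_{j_J}\to0$, this offset is at most $\eta_{j_0}Q_{j_0}^{-3}$ for large $T$.
We take this disc as $S_\tau\Gamma'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:step}}
\label{sec:measure}
Let $V$ and $\kappa$ be as in Lemma \ref{lem:loop}. By the ergodic theorem, there
are arbitrarily large $T$ with
\[
\bar\mu(V\cap\bar\psi^{-T}V)\ge\bar\mu(V)^2/2 .
\]
Fix such a $T$, large enough that $\big|\log|\hpsi^Tx|\big|\le\delta T$ on $V$
and that the estimates below hold. Divide $[-\delta T,\delta T]$ into
$\lceil2\delta T/\kappa\rceil$ equal intervals. Partition
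$V\cap\bar\psi^{-T}V$ according to the interval containing $\log|\hpsi^Tx|$ and
to the atoms of $\CP$ containing $\psi^s\pi x$ for $0\le s<t_J$. By
\eqref{eq:alpha} and \eqref{eq:J}, we have $|\CP|^{t_J}\le2^{\eps T}$. Thus one
of the pieces, $W$, has $\bar\mu(W)\ge2^{-2\eps T}$. Pick a \emph{non-zero}
number $\tau$ in the interval corresponding to $W$, so that
\[
0<|\tau|\le\delta T .
\]

Let $X\subset W$ be a maximal set such that $\pi x'\notin B_T(\pi x,\gamma)$ for
distinct $x,x'\in X$. The sets $B_T(\pi x,\gamma)$, $x\in X$, cover $\pi W$, and
hence \eqref{eq:BK} gives
\[
|X|\ge2^{(h-3\eps)T}.
\]
Distinct points of $X$ have the same $\CP$-itinerary before the time $t_J$.
Therefore, their projected orbits are more than $\gamma$ apart at some time
$s\in[t_J,T)$.

Set $F=S_{-\tau}\circ\hpsi^T$; then $\pi F=\psi^T\pi$. Let $Y$ be the set of
points $p\in N$ such that
\begin{itemize}
\item[(i)] $1/2\le|F^ip|\le2$ for all $i\ge0$;
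\item[(ii)] there is an $m$-dimensional subspace of $T_pN$ all of whose vectors
$w$ satisfy
\[
|DF^{i'}w|\ge(2\ell_0)^{-2}\,2^{\lambda T(i'-i)}|DF^iw|
\quad\text{for all }0\le i\le i'.
\]
\end{itemize}
The set $Y$ is compact, and $F(Y)\subset Y$.

Take any sequence $x_0,x_1,\dots$ in $X$. Starting with an admissible disc
$\Gamma^0$ in $\bp(x_0)$ and applying Lemma \ref{lem:loop} repeatedly, we obtain
admissible discs $\Gamma^i$ in $\bp(x_i)$ with
$\Gamma^i\xrightarrow{T}S_\tau\Gamma^{i+1}$. In particular,
$\Gamma^{i+1}\subset F(\Gamma^i)$. The nested compact sets $F^{-i}(\Gamma^i)$
have a common point $p$. This point lies in $Y$, with $T_p\Gamma^0$ as the
subspace in (ii).

By \eqref{eq:shadow}, if two sequences differ in the $i$-th place, then the
projected orbits of the corresponding points are at least $\gamma/2$ apart at
some time in $[iT,(i+1)T)$. They are therefore at least $\gamma\Lambda^{-T}/2$
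apart at the time $iT$. It follows that
\[
\htop\big(\psi^T|_{\pi Y}\big)\ge\log|X|\ge(h-3\eps)T .
\]
By the variational principle, $\psi^T$ has an ergodic measure $\nu$ on $\pi Y$
with entropy at least $(h-4\eps)T$. Since $Y$ is compact, $\nu$ lifts to an
ergodic measure of $F$ on $Y$. Let $\bar\nu$ be the image of this lift in $SM$.
It is ergodic for $\bar\psi^T$.

Apply Lemma \ref{lem:exponents} to $\psi^T$ and $\bar\nu$, denoting the exponents
of $\nu$ for $\psi^T$ by $\lambda_1,\dots,\lambda_{2n}$. By (i), we have
$\lambda_*=\tau$. Thus $\tau$, and by symmetry $|\tau|$, is one of the
$\lambda_i$. By (ii), at least $m=2u$ of the $4n$ numbers $\lambda_i$ and
$\lambda_i-\tau$ are at least $\lambda T$. Hence at least $u$ of the $\lambda_i$
satisfy
\[
\lambda_i\ge(\lambda-\delta)T>\delta T\ge|\tau| .
\]
Together with $|\tau|>0$, these give at least $u+1$ positive exponents. The
measure $T^{-1}\sum_{0\le s<T}\psi^s_*\nu$ is ergodic for $\psi$. Its entropy is
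at least $h-4\eps$ and its exponents are the numbers $\lambda_i/T$. \qed

\subsection{Proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Take $j_{\min}$ so large that all the maps $\psi_\xi$ lie in the given
neighborhood, and let $\psi=\psi_\xi$ be as at the beginning of this section. By
\eqref{eq:psi}, $\psi$ is a $C^r$-limit of the required form. Let $\mu$ be an
ergodic measure of $\psi$ with positive entropy. Applying Theorem \ref{thm:step}
at most $n-1$ times, with $\eps$ small, we obtain an ergodic hyperbolic measure
with entropy at least $h_\mu(\psi)-4n\eps$. By Katok's theorem,
$h_\mu(\psi)\le\hhyp(\psi)$. The variational principle now gives
$\htop(\psi)\le\hhyp(\psi)$, and the opposite inequality is obvious.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The set $\{\hhyp>\htop-\eps\}$ is open because $\htop-\hhyp$ is upper
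semicontinuous in the $C^\infty$-topology. To prove that it is dense, fix
$\varphi$ and a $C^\infty$-neighborhood $\mathcal U$ of $\varphi$. For every
large $r$, there is a $C^r$-open set $\mathcal U_r\ni\varphi$ whose smooth
elements, in the group under consideration, lie in $\mathcal U$. Choose $r$ and
then $\mathcal U_r$ so that
\[
\frac{4n}{r}\log^+\|D\psi\|_{C^0}<\eps\quad\text{for all }\psi\in\mathcal U_r .
\]
Let $\psi\in\mathcal U_r$ be given by Theorem \ref{thm:C}, and let
$\psi_i=\varphi\circ g_i\to\psi$ in $C^r$, with $g_i\in\Ham(M,\omega)$. The maps
$\psi_i$ are smooth, they are Hamiltonian if $\varphi$ is, and they lie in
$\mathcal U$ for large $i$. By \eqref{eq:Yomdin} and the lower semicontinuity of
$\hhyp$,
\[
\limsup_{i\to\infty}\big(\htop(\psi_i)-\hhyp(\psi_i)\big)
<\htop(\psi)+\eps-\hhyp(\psi)=\eps .
\]
This proves density. Intersecting the sets for $\eps=1,1/2,1/3,\dots$, we obtain
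the residual set.
\end{proof}

Theorem \ref{thm:A} follows at once from Theorem \ref{thm:B} and
\eqref{eq:CGG}.

\section{A counterexample in dimension four}
\label{sec:four}
In this section we prove Theorem \ref{thm:D}. The construction combines two known
ingredients. One is an irrational symplectic torus in the spirit of Zehnder,
\cite{Ze}, which is also the basis of \cite{Ci}. The other is the example from
\cite[Sect.\ 2.3]{CGG} of a map of $\T^2$ whose entropy is carried by
non-contractible orbits.

Let $(x,y)=(x_1,x_2,y_1,y_2)$ be the coordinates on $\T^4=\R^4/\Z^4$. Fix an
irrational number $c$ and set
\[
\omega=dx_1\wedge dx_2+(dy_1-c\,dx_1)\wedge(dy_2-c\,dx_2).
\]
This is a symplectically aspherical manifold. Let $f^t$ be the flow of a
Hamiltonian $H(t,x)$ on $(\T^2,dx_1\wedge dx_2)$ and let $X_H$ be its vector
field. The same function, viewed on $\T^4$, has Hamiltonian vector field
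$(X_H,cX_H)$. Hence its time-one map $\varphi$ satisfies
\[
\varphi^k(x,y)=\big(x+v_k(x),\,y+c\,v_k(x)\big),
\]
where $v_k(x)\in\R^2$ is the displacement of the orbit of $x$ during the time
$k$, measured in the universal covering. The point $(x,y)$ is fixed by
$\varphi^k$ if and only if $v_k(x)$ and $c\,v_k(x)$ are both in $\Z^2$. Since $c$
is irrational, this means that $v_k(x)=0$.

Let $F(x_2)$ be a Morse function on the circle with two critical points and with
$F'=-1$ on an open interval $I$. With the convention $i_{X_F}\omega=-dF$, its
flow on $\T^2$ is $\dot x_1=-F'(x_2)$, $\dot x_2=0$. The time-one map is the
identity on $S^1\times I$. Let $K$ be a time-dependent Hamiltonian supported in a
small disc $\mathbb D\subset S^1\times I$ and such that $\varphi_K^1$ has a
horseshoe. Take $f^t=\varphi_F^t\circ\varphi_K^t$ for $0\le t\le1$. Then $f^1$ is
a factor of $\varphi$ and agrees with $\varphi_K^1$ on $\mathbb D$. Therefore,
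$\htop(\varphi)>0$.

For $x\in\mathbb D$, the vector $v_k(x)$ differs from $(k,0)$ by at most the
diameter of $\mathbb D$, and so is non-zero. For $x\notin\mathbb D$, we have
$v_k(x)=(-kF'(x_2),0)$. Thus, for every $k\ge1$, the fixed point set of
$\varphi^k$ consists of the two three-tori $\{F'(x_2)=0\}$. Near these tori,
\[
\varphi^k(x,y)=\big(x_1-kF'(x_2),\,x_2,\,y_1-ckF'(x_2),\,y_2\big).
\]
Since $F''\ne0$ on them, the graph of $\varphi^k$ intersects the diagonal
cleanly. Now perform the standard Morse--Bott perturbation, using a Morse
function with eight critical points on each three-torus. It gives arbitrarily
$C^\infty$-small Hamiltonian perturbations of $\varphi^k$ with exactly 16 fixed
points, all non-degenerate. By the definition of $b_\eps$, we conclude that
$b_\eps(\varphi^k)\le16$. \qed

\end{document}
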